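\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spec}{spec}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\eps}{\varepsilon}
\newcommand{\bA}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}

\title{The high energy spectrum of differential forms and spinors\\
on negatively curved universal coverings}
\author{Claude}
\date{Autonomous unpublished manuscript}

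\begin{document}
\maketitle

\begin{abstract}
We consider the universal covering of a closed manifold of negative sectional
curvature. We prove that the Hodge Laplacian has, in every degree, only finitely
many spectral gaps, and that its spectrum is purely absolutely continuous at high
energy. There the density of states is real analytic and has a complete asymptotic
expansion. No pinching condition is needed. The results hold for all self-adjoint
operators of Laplace type on Hermitian vector bundles, with arbitrary holonomy. For
Dirac operators we obtain two half-lines of purely absolutely continuous spectrum.
The proof continues the resolvent through the spectrum by a non-commutative
resummation of its Born series.
\end{abstract}

\section{Introduction}

Elliptic operators which commute with a cocompact group of isometries are the
standard model for waves in periodic media. At low energy their spectrum depends on
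the details of the coefficients. At high energy one expects a simpler picture, and
this leads to two questions:
\begin{enumerate}[(a)]
\item Does the spectrum contain a half-line?
\item Is the spectrum purely absolutely continuous at high energy?
\end{enumerate}

For periodic Schr\"odinger operators on $\mathbb R^n$, $n\ge2$, both answers are
positive. Question~(a) is the Bethe--Sommerfeld conjecture, proved for smooth
potentials in all dimensions in \cite{Par}, and (b) was answered in \cite{Tho}. We
refer to \cite{Kuc} for the history. The proofs use Floquet theory and hence need an
abelian group. On general coverings the spectrum has band structure under an
assumption on the group \cite{BS}, but there can be eigenvalues \cite{KOS} and any
prescribed finite number of gaps, see \cite{LP,ST} for functions and \cite{ACP} for
forms.

In negative curvature the known descriptions of the spectrum of forms and spinors
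require additional structure. On hyperbolic space it is computed in \cite{Don} and
\cite{Bun}. Strong pinching gives lower bounds \cite{DX}, and on asymptotically
hyperbolic manifolds there are no embedded eigenvalues \cite{Maz}. Ballmann, Mukherjee
and Polymerakis \cite{BMP} prove absolute continuity for functions on homogeneous and
on certain asymptotically harmonic Hadamard manifolds, and raise the corresponding
question for forms. The universal covering of a closed negatively curved manifold is in
general of none of these types.

Here we answer (a) and (b) affirmatively for forms and spinors on all such
coverings, and more generally for all self-adjoint systems of Laplace type. We make no
claim about the spectral type at low energy. There eigenvalues do occur, for instance
in the middle degree on even-dimensional hyperbolic spaces \cite{Don}.

Let us describe the difficulty. Geometric optics yields an approximate Green function
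whose relative error is smaller than any power of the frequency. This alone cannot
exclude gaps, since the same is true on the real line. In the Born series which
corrects the error there are two divergences. Backscattering from distant spheres
leads to integrals which do not converge absolutely. Forward scattering leads to terms
which grow along geodesics. The latter rotate the polarization of the wave and do not
commute, so they cannot be collected in a phase. We therefore estimate, instead of
the Green function, the matrix quotient of its values at neighbouring points. This is
done in the algebra of truncated power series in a coupling parameter, uniformly in
the order of truncation.

Several ingredients are borrowed. The stability of an outgoing Green function is the
mechanism behind absolutely continuous spectrum on trees \cite{Kle,KLW}, and in the
matrix-valued case on the Bethe strip \cite{KS}. Parametrices on the universal
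covering were used in \cite{Ber}. Mixing of the geodesic flow was applied to the
scalar Green function at the bottom of the spectrum in \cite{LL}. The infinite
products in Lemma~\ref{la:cross} are holonomies of nearly conformal cocycles as in
\cite{BGMV}. Our one deep input is the high frequency resolvent bound of Faure and
Tsujii \cite{FT} for contact Anosov flows on vector bundles, which continues the work
in \cite{Dol,Liv,NZ}.

The paper is organized as follows. After fixing the notation we state in
Section~\ref{sec:par} the main result on the resolvent, Theorem~\ref{thm:main}, and
construct a global parametrix. Section~\ref{sec:osc} has three parts. They treat
cocycles, backscattering from one point, and scattering along a geodesic. In
Section~\ref{sec:born} we sum the Born series. The final Section~\ref{sec:app}
contains the answers to (a) and (b), see Theorems~\ref{thm:spec}, \ref{thm:forms}
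and~\ref{thm:dirac}.

\subsection{Setting and notation}

Let $M$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$ and
negative sectional curvature. After scaling, the curvature lies in $[-b^2,-1]$. Let
$X$ be the universal covering and $\Gamma$ the deck group. We fix a Hermitian vector
bundle $E$ over $M$ with a unitary connection $\nabla$ and a smooth self-adjoint
section $V$ of $\End E$, and lift these data to $X$. Then
\[
  H:=\nabla^*\nabla+V
\]
is essentially self-adjoint on $C_c^\infty(X,E)$. Every formally self-adjoint
operator of Laplace type on $M$ has this form.

We write $r(x,z)=d(x,z)$ for the distance and $\tau(x,z)\colon E_z\to E_x$ for
parallel transport along the segment $[z,x]$. The volume element in polar coordinates
about $z$ is $\Theta(x,z)\,dr\,d\omega$, and $\Theta$ is symmetric. We fix a smooth,
positive, symmetric and $\Gamma$-invariant function $\theta$ on $X\times X$ with
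$\theta=\Theta$ for $r\ge1$ and $\theta=1$ near the diagonal. Derivatives of kernels
act on the first variable. For a kernel $a$ with invertible values we put
\[
  a(x,x';z):=a(x,z)\,a(x',z)^{-1}.
\]

The Gromov product $(y|z)_x:=\frac12(d(x,y)+d(x,z)-d(y,z))$ extends to the ideal
boundary $\partial X$. It satisfies
\begin{equation}\label{eq:base}
  (z|z')_y=(z|z')_c+d(c,y)-(y|z)_c-(y|z')_c .
\end{equation}
Let $x_\xi(t)$ be the ray from $x$ to $\xi\in\partial X$. We use the following
consequences of the comparison theorems, cf.\ \cite{Bou,BH}. Here $\delta_0$ is a
constant.
\begin{enumerate}[(G1)]
\item We have $(y|z)_x\ge\min\{(y|y')_x,(y'|z)_x\}-\delta_0$ and
  $0\le d(x,[y,z])-(y|z)_x\le\delta_0$. The points of $[x,y]$ and $[x,z]$ at distance
  $t\le(y|z)_x$ from $x$ are $\delta_0$-close.
\item We have $\sin\frac12\angle_x(y,z)\le e^{-(y|z)_x}$. For $\xi,\eta\in\partial X$
  also $e^{-b(\xi|\eta)_x}\le\sin\frac12\angle_x(\xi,\eta)$ and
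  $d(x_\xi(t),x_\eta(t))\le e^{t-(\xi|\eta)_x}$.
\end{enumerate}
For a function $\psi$ on a subset of $X$ or $\partial X$ with values in a
finite-dimensional normed space, and for $\vartheta>0$, let
\[
  \norm\psi_{c,\vartheta}:=\sup_y\norm{\psi(y)}+\sup_{y\ne y'}
  e^{\vartheta(y|y')_c}\norm{\psi(y)-\psi(y')}.
\]
This norm is submultiplicative. A function on $X$ of finite norm need not be
continuous, but it has boundary values. If $\xi_y$ is the endpoint of the ray from $c$
through $y$, then
$\norm{\psi(y)-\psi(\xi_y)}\le\norm\psi_{c,\vartheta}\,e^{-\vartheta d(c,y)}$. We
define the cones
\[
  \cC_c(z,z';L):=\{y\mid (y|z)_c\le L,\ (y|z')_c\le L\}.
\]
If $\psi$ is supported in $\cC_c(z,z';L)$, then by (G1) its norm is at most $C_L$
times the norm of its restriction to $\cC_c(z,z';L+\delta_0)$. We use this without
further mention.

The energy is $k^2$. With $\Lambda:=(n-1)b+2$ we set
\[
  D:=\{k\mid\Re k>k_0,\ -\delta<\Im k<\Lambda+1\},\qquad
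  D_+:=\{k\in D\mid\Im k>\Lambda\}.
\]
The number $\delta\in(0,1)$ is fixed in Proposition~\ref{prop:back}, and $k_0$ is
enlarged finitely many times. All $k$-dependent functions are Borel in the space
variables and holomorphic in $k$, with norms locally bounded in $k$. An integral which
converges absolutely on $D_+$ is said to \emph{continue} if it extends holomorphically
to $D$. Finally,
\[
  w(x,z):=e^{ikr(x,z)}\theta(x,z)^{-1/2},\qquad
  \alpha:=\tfrac18,\qquad\sigma:=\tfrac1{16},\qquad\eps:=\abs k^{-1/2}\le\sigma/8 .
\]

\section{The resolvent and a global parametrix}\label{sec:par}

We recall the Hadamard parametrix, see \cite[Section~17.4]{Hor} and
\cite[Section~2.5]{BGV}. Let $\Phi_j(x,z)$ be the heat coefficients of $H$, so that
$\Phi_0=(r^{n-1}/\Theta)^{1/2}\tau$. Let $P_j(r)$ be the kernel of
$j!\,(-\Delta-k^2)^{-j-1}$ on $\mathbb R^n$, continued from $\Im k>0$. It is a
constant multiple of $(k/r)^{n/2-1-j}H^{(1)}_{n/2-1-j}(kr)$. Then
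\begin{equation}\label{eq:had}
  G^J:=\sum_{j=0}^JP_j\Phi_j\qquad\text{satisfies}\qquad
  (H-k^2)G^J(\cdot,z)=\delta_z+P_J\,H\Phi_J(\cdot,z).
\end{equation}

\begin{Theorem}\label{thm:main}
There are $\delta>0$ and $k_0>0$ such that for all
$\varphi,\varphi'\in C_c^\infty(X,E)$ the function
$k\mapsto\langle\varphi,(H-k^2)^{-1}\varphi'\rangle$ extends holomorphically from
$\{\Re k>k_0,\ \Im k>0\}$ to $\{\Re k>k_0,\ \Im k>-\delta\}$. Moreover, for every
$p>0$ and all sufficiently large $J$, the continued kernel $G_k$ satisfies
\[
  \sup_{0<d(x,z)\le1}\norm{G_k(x,z)-G^J(x,z)}=O(k^{-p})\qquad(k\to+\infty).
\]
\end{Theorem}

The proof is completed in Section~\ref{sec:born}. The first step is to extend $G^J$ to
large distances, with an error which is small relative to the parametrix itself. For
this we need a lemma on transport equations.

Consider smooth $\Gamma$-equivariant tensor fields $Y(x,z)$ on $\{r\ge1\}$, which are
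tensors at $x$, possibly with values in $\End E_x$. Let $\cS$ be the space of those
for which all seminorms
\[
  \sup_x\norm{\nabla^lY(x,\cdot)}_{x,\vartheta}\qquad(l\ge0,\ 0<\vartheta<3/4)
\]
are finite. It is closed under products, contractions and $\nabla$. If all derivatives
of $Y$ are bounded, it suffices to check the case $l=0$. Indeed, for $(z|z')_x\ge2$
one can apply the interpolation inequalities for $C^l$ norms to
$Y(\cdot,z)-Y(\cdot,z')$ on the unit ball about $x$. We write $O_\cS$ for bounds which
hold in each seminorm.

Let $v:=\nabla r$ and $B:=\nabla v$. Then $Bv=0$, and $1\le B\le b\coth b$ on
$v^\perp$ for $r\ge1$. Thus $\tilde B:=B+v\otimes dr\ge1$.

\begin{Lemma}\label{la:transport}
We have $v\in\cS$. Furthermore, let $Y$ be a smooth equivariant solution of
$\nabla_vY+\mathsf AY=h$. Assume that $h\in\cS$, and that the endomorphism field
$\mathsf A$ lies in a bounded subset of $\cS$ and satisfies $\Re\mathsf A\ge3/4$. Then
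$Y\in\cS$. Each seminorm of $Y$ is at most a constant times a finite sum of seminorms
of $h$ and of $C^l$ norms of $Y$ on $\{1\le r\le2\}$.
\end{Lemma}

\begin{proof}
The tensors $\nabla r$ and $\nabla^2r$ are bounded. For $l\ge3$ we differentiate
$\abs{\nabla r}^2=1$ exactly $l$ times and commute derivatives. This gives
\[
  \nabla_v\nabla^lr+(B_1+\dots+B_l)\nabla^lr=h_l .
\]
Here $B_i$ is $B$ acting on the $i$-th slot, and $h_l$ is a polynomial in $\nabla^jr$,
$1\le j<l$, and in derivatives of the curvature. Differentiating only $l-1$ times
shows that each contraction of $\nabla^lr$ with $v$ is such a polynomial, too. So we
may replace $B$ by $\tilde B$. The resulting equation is uniformly damped along the
rays from $z$, and its data at $r=1$ are bounded by cocompactness. By induction all
$\nabla^lr$ are bounded. By (G2) we have $\abs{v(x,z)-v(x,z')}\le2e^{-(z|z')_x}$, so
$v\in\cS$.

In the same way $\nabla^lY$ solves a transport equation with coefficient
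$\mathsf A+B_1+\dots+B_l$. Its right hand side is linear in $\nabla^lh$ and in lower
derivatives of $Y$, with bounded coefficients. Hence all derivatives of $Y$ are
bounded.

Now let $S:=(z|z')_x\ge2$, and indicate the second variable by an index. The
difference $Z:=Y_z-Y_{z'}$ satisfies
\[
  \nabla_{v_z}Z+\mathsf A_zZ
  =h_z-h_{z'}-(\mathsf A_z-\mathsf A_{z'})Y_{z'}-\nabla_{v_z-v_{z'}}Y_{z'} .
\]
At the point of $[x,z]$ at distance $t\le S-1$ from $x$, the right hand side is
$O(e^{-\vartheta(S-t)})$. Therefore
\[
  \abs{Z(x)}\le Ce^{-3S/4}+C\int_0^{S-1}e^{-3t/4}e^{-\vartheta(S-t)}\,dt
  \le Ce^{-\vartheta S}.
\]
All these bounds are linear in the data.
\end{proof}

Let $a(x,z)\colon E_z\to E_x$ be smooth, equivariant and invertible. Put
$\beta:=(\nabla a)a^{-1}$ and $q:=\beta(v)$, and let $\perp$ denote the component of a
one-form orthogonal to $dr$. Antisymmetrizing $\nabla^2a$ and inserting $v$ gives
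\begin{equation}\label{eq:beta}
  \nabla_v\beta^\perp+\beta^\perp\tilde B-[q,\beta^\perp]
  =\bigl(\nabla q+R^E(v,\cdot)\bigr)^\perp ,
\end{equation}
where $R^E$ is the curvature of $E$. If $a'$ is a second such kernel, then
$Y:=(\beta-\beta')^\perp$ solves
\begin{equation}\label{eq:betadiff}
  \nabla_vY+Y\tilde B-[q,Y]=\bigl(\nabla(q-q')+[q-q',\beta']\bigr)^\perp .
\end{equation}
We apply Lemma~\ref{la:transport} to \eqref{eq:beta} for $a=\tau$, where $q=0$, and for
the scalar kernel $a=\theta^{-1/2}$, where $q=q_0:=-\frac12\dv v$. It follows that
$(\nabla\tau)\tau^{-1}$ and $\nabla\log\theta$ belong to $\cS$. They are also bounded
for $r\le1$. Consequently
\begin{equation}\label{eq:holder}
  \norm{\nabla r(x,\cdot)}_{x,1/2}+\norm{\nabla\log\theta(x,\cdot)}_{x,1/2}
  +\norm{\tau(x,x';\cdot)}_{x,1/2}\le C\qquad(d(x,x')\le1).
\end{equation}

\begin{Proposition}\label{prop:par}
Let $m\in\mathbb N$. If $J$ and then $k_0$ are sufficiently large, there are
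equivariant kernels $G_0$, $g$ and $\rho$ with the following properties for $k\in D$.
\begin{enumerate}[(i)]
\item $(H-k^2)G_0(\cdot,z)=\delta_z+R(\cdot,z)$, where $R(x,z)=\rho(x,z)g(x,z)$ and
  $\norm{\rho(x,\cdot)}_{x,1/2}\le\abs k^{-m}$.
\item $G_0=G^J$ for $r\le1$. The kernel $G^\flat:=G_0-g$ vanishes for $r\ge1$, and
  $\norm{G^\flat}\le\abs k^{n+1}r^{1-n}$.
\item $g=\kappa w\hat g$, where $\kappa$ is a non-zero constant times $k^{(n-3)/2}$.
  The kernel $\hat g$ has invertible values, $\hat g(z,z)=1$, and
  \[
    \norm{\hat g(x,x';\cdot)-\tau(x,x';\cdot)}_{x,1/2}\le\abs k^{-3/4}
    \qquad(d(x,x')\le1).
  \]
\end{enumerate}
\end{Proposition}

\begin{proof}
We use the standard bounds for Hankel functions. For $r\le4$ they give
$\abs{P_j}\le C\abs k^nr^{1-n}$, and $\abs{P_J}\le C\abs k^{n/2-1-J}$ if $J>n/2$. For
$\frac12\le r\le4$ they give $e^{-ikr}P_j=O(\abs k^{(n-3)/2-j})$ and
\[
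  G^J=\kappa e^{ikr}a_*,\qquad a_*=\Theta^{-1/2}\tau+O(\abs k^{-1}),
\]
both with all derivatives. Using a cutoff we change $a_*$ on $\{r<1\}$ so that it
equals $\theta^{-1/2}\tau+O(\abs k^{-1})$ on $\{r\le4\}$ and $\tau$ near the diagonal.
Let $q_*:=(\nabla_va_*)a_*^{-1}$.

Let $q=q_0+O_\cS(\abs k^{-1})$ be equal to $q_*$ for $1\le r\le2$. We define an
invertible kernel $a$ by $a=a_*$ for $r\le1$ and $\nabla_va=qa$ for $r\ge1$. As $q_0$
is scalar, $[q,\cdot]=O(\abs k^{-1})$, and Lemma~\ref{la:transport} applies to
\eqref{eq:betadiff}. Comparing $a$ with $\theta^{-1/2}\tau$, we see that their
logarithmic derivatives differ by $O_\cS(\abs k^{-1})$, and by $O(\abs k^{-1})$ for
$r\le1$. Integration along $[x',x]$ proves (iii) for $\hat g:=\theta^{1/2}a$.

For $r\ge1$ we have $(H-k^2)(e^{ikr}a)=\rho[q]\,e^{ikr}a$, where, in an orthonormal
frame,
\[
  \rho[q]=-2ik(q-q_0)-\sum_i\bigl((\nabla_i\beta)_i+\beta_i\beta_i\bigr)+V .
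\]
We choose $q$ by a finite iteration. Let $q_1$ be obtained with a cutoff in $r$ from
$q_*$ for $r\le3$ and $q_0$ for $r\ge4$. Then $\rho[q_1]=O_\cS(1)$. Let $\rho_*$ be
$\rho[q_1]$ times a cutoff which is $1$ for $r\le2$ and $0$ for $r\ge3$. By
\eqref{eq:had}, $\rho_*=O_\cS(\abs k^{-m-1})$ if $J$ is large. Define
\[
  q_{l+1}:=q_l+(2ik)^{-1}\bigl(\rho[q_l]-\rho_*\bigr).
\]
Inductively $q_l=q_*$ and $\rho[q_l]=\rho_*$ for $r\le2$. In
$\rho[q_{l+1}]-\rho_*$ only the change of the terms containing $\beta$ remains. So
\eqref{eq:betadiff} and Lemma~\ref{la:transport} give
$\rho[q_l]-\rho_*=O_\cS(\abs k^{1-l})$ by induction.

We take $q=q_{m+2}$ and $g:=\kappa e^{ikr}a$. Put $G_0:=G^J$ for $r\le2$ and $G_0:=g$
for $r\ge1$, which is consistent. Then $\rho=\rho[q]$ for $r\ge1$ and
$\rho=P_J(H\Phi_J)g^{-1}$ for $r\le1$. This proves (i) and (ii).
\end{proof}

From now on the exponents $C$ in expressions $\abs k^C$ depend only on $M$ and $E$.
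In particular they are independent of $m$, since we use the parametrix only through
(i)--(iii).

\section{Oscillatory integrals on the universal covering}\label{sec:osc}

We estimate the integrals which occur in the Born series. In
Section~\ref{sec:coc} we introduce the class of matrix quotients. In
Section~\ref{sec:back} we treat waves which return to their starting point, and in
Section~\ref{sec:line} we reduce the general case to this one.

\subsection{Admissible cocycles}\label{sec:coc}

Let $\bA:=\mathbb C[s]/(s^{\ell+1})$. We give homomorphisms between fibres with
coefficients in $\bA$ the norm $\norm{\sum s^jZ_j}:=\sum\norm{Z_j}$, built from
operator norms. It is submultiplicative. No constant below, including $k_0$, depends
on $\ell$.

\begin{Definition}
An equivariant function $U(x,x';z)\in\operatorname{Hom}(E_{x'},E_x)\otimes\bA$ is an
\emph{admissible cocycle}, if for all $k\in D$ we have $U(x,x;z)=1$,
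$U(x,x';z)U(x',x'';z)=U(x,x'';z)$ and
\[
  \norm{U(x,x';\cdot)-\tau(x,x';\cdot)}_{x,\alpha}\le\eps\qquad(d(x,x')\le1).
\]
\end{Definition}

Both $\tau(x,x';z)$ and $\hat g(x,x';z)$ are admissible. Since $\tau$ is unitary,
subdividing $[x,x']$ gives for all $x,x',z$
\begin{equation}\label{eq:growth}
  \norm{U(x,x';z)-\tau(x,x';z)}\le e^{\eps(d(x,x')+1)}-1,\qquad
  \norm{U(x,x';z)}\le2e^{\eps d(x,x')}.
\end{equation}
Given a base point $c$, the change of the source from $z$ to $z'$ is described by
\[
  Q_{z,z'}(y):=U(c,y;z)\,U(y,c;z').
\]

\begin{Lemma}\label{la:cross}
Let $U$ be admissible, let $y,y'\in\cC_c(z,z';L)$ and $\phi\in\{r,\log\theta\}$. Then
\begin{align}
  \abs{\phi(y,z)-\phi(y',z)-\phi(y,z')+\phi(y',z')}
    &\le C_L\,e^{-(y|y')_c/2-(z|z')_c/2},\label{eq:cross1}\\
  \norm{Q_{z,z'}(y)-Q_{z,z'}(y')}
    &\le C_L\,e^{-\sigma(y|y')_c-\alpha(z|z')_c}.\label{eq:cross2}
\end{align}
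\end{Lemma}

\begin{proof}
A point $p\in[y,y']$ is $\delta_0$-close to $[c,y]\cup[c,y']$. Gromov products based
at $c$ increase along segments issuing from $c$, so $p\in\cC_c(z,z';L+\delta_0)$. By
\eqref{eq:base},
\begin{equation}\label{eq:sep}
  (z|z')_p\ge(z|z')_c+d(c,p)-2L-2\delta_0 .
\end{equation}
If $t$ is the arc length parameter of $p$, the triangle inequality gives
$d(c,p)\ge(y|y')_c+\abs{t-t_0}$ for some $t_0$. Now \eqref{eq:cross1} follows by
integrating $\nabla\phi(p,z)-\nabla\phi(p,z')$ along $[y,y']$ and using
\eqref{eq:holder}.

Write $Q=Q_{z,z'}$. For $p,p'\in[y,y']$ with $d(p,p')\le1$ we have
\[
  Q(p)Q(p')^{-1}-1=U(c,p;z)\bigl[U(p,p';z')-U(p,p';z)\bigr]U(p',c;z).
\]
By \eqref{eq:holder}, \eqref{eq:growth} and \eqref{eq:sep}, and since
$\alpha-2\eps\ge\sigma$, its norm is at most $Ce^{-\alpha(z|z')_c-\sigma d(c,p)}$.
These bounds are summable along a subdivision of $[y,y']$ into unit steps. Multiplying,
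we bound $Q(y)Q(y')^{-1}-1$ by the right hand side of \eqref{eq:cross2}. The point $c$
belongs to the cone and $Q(c)=1$. Hence $Q$ is bounded on the cone, and
\eqref{eq:cross2} follows.
\end{proof}

The hypothesis of the lemma is symmetric in the two pairs, and any of the four points
may be $c$. In particular, from $U(x,c;y')=U(x,c;y)Q_{y,y'}(x)$ we get
\begin{equation}\label{eq:source}
  \norm{U(x,c;\cdot)}_{c,\alpha}\le C_L\,e^{\eps d(x,c)}
  \qquad\text{on }\cC_c(x,x;L).
\end{equation}

\subsection{Backscattering}\label{sec:back}

Let $\varphi_t$ be the geodesic flow on the unit tangent bundle $SM$. For a section
$\Psi$ of the pull-back of $\End E$ to $SM$, let $(L_t\Psi)(u)$ be the parallel
transport of $\Psi(\varphi_tu)$ back to $u$. We pair such sections with sections of the
dual bundle by means of the Liouville measure. The following statement is contained in
the band structure theorem of \cite{FT}, which holds for lifts of smooth contact Anosov
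flows to vector bundles.

\begin{Theorem}[\cite{FT}]\label{thm:FT}
There are $c_0,C_0>0$ and $m_0\in\mathbb N$ such that for all smooth sections
$\Psi_1,\Psi_2$ the function
\[
  \mathcal L(\mu):=\int_0^\infty e^{-\mu t}\langle\Psi_1,L_t\Psi_2\rangle\,dt
  \qquad(\Re\mu>0)
\]
extends holomorphically to $\{-c_0\le\Re\mu\le1,\ \abs{\Im\mu}\ge C_0\}$, and there
$\abs{\mathcal L(\mu)}\le
C_0\abs\mu^{m_0}\norm{\Psi_1}_{C^{m_0}}\norm{\Psi_2}_{C^{m_0}}$.
\end{Theorem}

Indeed, the lift is unitary. So the first band of resonances lies strictly to the left
of the imaginary axis, by at least half the minimal growth rate of the unstable
Jacobian. To the right of this band, and for large imaginary part, the resolvent of the
generator is bounded on an anisotropic Sobolev space between $C^{m_0}$ and its dual. No
ergodicity of the frame flow is required, since low frequencies are excluded.

We fix $\chi\in C_c^\infty((-1,1))$ with $\chi\ge0$ and $\int\chi=1$, and put
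$D_K:=\{k\in D\mid K<\Re k<4K\}$.

\begin{Lemma}\label{la:mix}
For $\vartheta\in(0,1)$ and $p>0$ there is $A\ge16$, independent of $\delta$, such
that for large $K$, $T=A\log K$ and $k\in D_K$
\[
  \Bigl|\int\chi(t-T)e^{2ikt}\langle\Psi_1,L_t\Psi_2\rangle\,dt\Bigr|
  \le CK^{-p}e^{2\delta T}\norm{\Psi_1}_{C^\vartheta}\norm{\Psi_2}_{C^\vartheta}.
\]
\end{Lemma}

\begin{proof}
Let both H\"older norms be $1$. We mollify the sections at scale $K^{-p/\vartheta}$.
This changes the integral by $O(K^{-p}e^{2\delta T})$, and the product of the new
$C^{m_0}$ norms is $O(K^{2m_0p/\vartheta})$. With
$\tilde\chi(\mu):=\int\chi(t)e^{\mu t}dt$, the integral for the mollified sections
equals
\[
  \frac1{2\pi i}\int_{\Re\mu=1/T}\mathcal L(\mu)\,
  e^{(\mu+2ik)T}\,\tilde\chi(\mu+2ik)\,d\mu .
\]
On this line $\abs{\mathcal L}\le CT$, and $\tilde\chi$ decays rapidly in vertical
strips. We move the part $\abs{\Im\mu+2\Re k}\le K$ of the contour to $\Re\mu=-c_0$.
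The moved part is $O(K^{m_0+2m_0p/\vartheta}e^{(2\delta-c_0)T})$, and all other parts
are $O(K^{-\infty}e^{2\delta T})$. It remains to choose $A$ large.
\end{proof}

Let $U$ be admissible. Let $f(x,z)\in\End(E_x)\otimes\bA$ be equivariant, with finite
norm $\norm f:=\sup_x\norm{f(x,\cdot)}_{x,\alpha}$. A wave which starts at $o$ and is
scattered back at $y$ is described by
\begin{equation}\label{eq:Y}
  Y_o(y):=w(o,y)^2\,\hat g(o,y)\,f(y,o)\,U(y,o;o)\in\End(E_o)\otimes\bA .
\end{equation}
For real $k$ the integral of $\abs w^2$ over a sphere about $o$ does not decay. So the
next result rests on cancellation.

\begin{Proposition}\label{prop:back}
There is $\delta>0$, depending only on $M$ and $E$, such that the following holds for
large $k_0$. Let $o\in X$, and let $\psi$ be a function on $X$ whose values are linear
maps from $\End(E_o)\otimes\bA$ to a finite-dimensional normed space. Then
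\[
  I(\psi):=\int_X\psi(y)\,Y_o(y)\,dy
\]
continues, and $\norm{I(\psi)}\le\abs k^C\norm\psi_{o,\sigma}\norm f$ for $k\in D$.
\end{Proposition}

\begin{proof}
By duality we may assume that the values of $\psi$ are linear functionals. It suffices
to work on each $D_K$, because these sets and their non-empty intersections are convex
and meet $D_+$. We put $T:=A\log K$ and $\delta:=\sigma/(2A)$, where $A\ge16$ is chosen
in Step~3. Thus $e^{2\delta T}=K^\sigma$. By cocompactness all constants are uniform in
$o$. We abbreviate $\norm\psi=\norm\psi_{o,\sigma}$.

\emph{Step 1: a renewal equation.}
By \eqref{eq:growth},
$\norm{Y_o(y)}\le4\norm f\,\theta(o,y)^{-1}e^{\sigma d(o,y)/2}$. Hence a change of the
integrand which gains a factor $K^Ce^{-\sigma d(o,y)}$ over this bound has an integral
which converges absolutely on $D_K$ and is at most $K^C\norm\psi\norm f$. We call such
an integral a \emph{remainder}. Up to a remainder we may replace $\psi(y)$ by
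$\psi(\xi_y)$. So we regard $I$ as a functional on H\"older functions on $\partial X$.

For $a,c\in X$ define
\begin{equation}\label{eq:S}
  S_{a,c}(y)Z:=w(a,c;y)^2\;\hat g(a,c;y)\;Z\;Q_{c,a}(y)\,U(c,a;a),
\end{equation}
with $Q$ based at $c$. By the cocycle identity, $S_{a,c}(y)Y_c(y)$ is the expression
$Y_a(y)$ with $f(y,a)$ replaced by $f(y,c)$. By Lemma~\ref{la:cross} and
\eqref{eq:source}, $S_{a,c}$ is H\"older on the cones $\cC_c(a,a;L)$ and has boundary
values there.

Choose $\zeta\in C_c^\infty(X)$ with $\zeta\ge0$ and $\sum_\gamma\zeta(\gamma^{-1}x)=1$,
supported in a ball of fixed radius $L_0$ about $o$. The functions
\[
  p_\gamma(\xi):=\int\chi(t-T)\,\zeta\bigl(\gamma^{-1}o_\xi(t)\bigr)\,dt
  \qquad(\gamma\in\Gamma)
\]
form a partition of unity on $\partial X$. Only those $\gamma$ with
$\abs{d(o,\gamma o)-T}\le L_0+1$ contribute, and there are at most $K^C$ of them. We
have $(\xi|o)_{\gamma o}\le L_0$ on the support of $p_\gamma$, and
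$\abs{p_\gamma(\xi)-p_\gamma(\eta)}\le Ce^{T-(\xi|\eta)_o}$ by (G2). Let $\gamma$ act
on endomorphisms by conjugation, and define the transfer operator
\[
  (\cM\psi)(\xi):=\sum_\gamma
  p_\gamma(\gamma\xi)\;\psi(\gamma\xi)\circ S_{o,\gamma o}(\gamma\xi)\circ\gamma .
\]

Consider $I(p_\gamma\psi)$. Integrals over $\{d(o,y)\le T+1\}$ are remainders. Outside
this ball the integrand is supported in $\cC_{\gamma o}(o,o;L_0)$. There we replace
$f(y,o)$ by $f(y,\gamma o)$, which turns $Y_o$ into $S_{o,\gamma o}Y_{\gamma o}$. Next
we evaluate $p_\gamma\psi S_{o,\gamma o}$ at the endpoint of the ray from $\gamma o$
through $y$. Both changes produce remainders. Indeed,
$(o|\gamma o)_y\ge d(o,y)-d(o,\gamma o)$, the H\"older norms of $p_\gamma$ and
$S_{o,\gamma o}$ are at most $K^C$, and moving the base point from $o$ to $\gamma o$
costs another factor $K^C$. Finally we substitute $\gamma y$ for $y$ and use
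equivariance. Summing over $\gamma$ we obtain on $D_K\cap D_+$
\begin{equation}\label{eq:renewal}
  I(\psi)=I(\cM\psi)+\mathcal R(\psi),
\end{equation}
where $\mathcal R$ is a remainder, linear in $\psi$. We will show that
$\norm\cM\le K^C$ and $\norm{\cM^2}\le\frac12$ on $D_K$. Then
$\mathcal R((1-\cM)^{-1}\psi)$ is the desired continuation of $I(\psi)$, and it
satisfies the stated bound.

\emph{Step 2: bounds without cancellation.}
Let $\nu_x$ be the probability measure on $\partial X$ given by the round measure on
$S_xX$. Write
\[
  w(x,x';\xi)^2=e^{2ik\,\mathsf b(x,x';\xi)}\,\mathsf J(x,x';\xi),
\]
where $\mathsf b$ is the limit of $d(x,y)-d(x',y)$ and $\mathsf J$ that of
$\theta(x',y)/\theta(x,y)$ as $y\to\xi$. Then
$\mathsf J(x,x';\cdot)=d\nu_x/d\nu_{x'}$. To see this, restrict the measure
$\theta(x,y)^{-1}dy/(t\abs{S^{n-1}})$ to the ball of radius $t$ about $x$. It
converges weakly to $\nu_x$ on $X\cup\partial X$ as $t\to\infty$, and centering the
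ball at $x'$ changes it by a measure of mass $O(1/t)$.

For a contributing $\gamma$ let $a:=\gamma^{-1}o$ and
\[
  \Omega_\gamma:=\{\xi\mid(\xi|a)_o\le L_0+\delta_0+1\},\qquad
  \mathsf J_\gamma:=\sup_{\Omega_\gamma}\mathsf J(a,o;\cdot).
\]
By (G2), $\nu_o(\Omega_\gamma)\ge\frac12$. By \eqref{eq:cross1}, the values of
$\mathsf J(a,o;\cdot)$ on $\Omega_\gamma$ are comparable. Hence
$\mathsf J_\gamma\le C\nu_a(\Omega_\gamma)=C\nu_o(\gamma\Omega_\gamma)$. If
$\xi\in\gamma\Omega_\gamma$, then $\gamma o$ is at bounded distance from $o_\xi(T)$.
So the sets $\gamma\Omega_\gamma$ have bounded overlap, and
\begin{equation}\label{eq:sumJ}
  \sum_\gamma\mathsf J_\gamma\le C .
\end{equation}

On $\Omega_\gamma$ we have $\mathsf b(a,o;\cdot)=T+O(1)$, and \eqref{eq:base} gives
$(\gamma\xi|\gamma\eta)_o\ge(\xi|\eta)_o+T-C$. Moreover $\eps T\to0$. We use
Lemma~\ref{la:cross}, \eqref{eq:source} and the inequality
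$\min\{1,Kt^{1/2}\}\le K^{2\sigma}t^\sigma$. They show that $S_{a,o}$ is bounded on
$\Omega_\gamma$ by $CK^\sigma\mathsf J_\gamma$, and that its H\"older norm there is at
most $CK^{3\sigma}\mathsf J_\gamma$. With \eqref{eq:sumJ} we arrive at
\begin{equation}\label{eq:LY}
  \norm{\cM\psi}\le CK^\sigma e^{-\sigma T}\norm\psi+CK^{3\sigma}\norm\psi_\infty .
\end{equation}

Let $S^0$ and $\cM^0$ be obtained by replacing $\hat g$ and $U$ by $\tau$. Then
\eqref{eq:LY} holds for $\cM^0$ as well. By \eqref{eq:cross2}, both for $U$ and for
$\tau$ we have $Q_{o,a}(\xi)=Q_{o,a}(o_\xi(T))+O(e^{-\sigma T})$ on $\Omega_\gamma$,
and $e^{-\sigma T}\le K^{-1}$. After this replacement all cocycles in \eqref{eq:S}
connect points at distance $O(T)$. So \eqref{eq:growth} and \eqref{eq:sumJ} give
\begin{equation}\label{eq:pert}
  \norm{(\cM-\cM^0)\psi}_\infty\le CK^{\sigma-1/2}\,T\,\norm\psi_\infty .
\end{equation}

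\emph{Step 3: cancellation.}
We claim that, for a suitable $A$,
\begin{equation}\label{eq:cancel}
  \norm{\cM^0\psi}_\infty\le CK^{-1}\norm\psi .
\end{equation}
The operator $\cM^0$ acts on each power of $s$ separately, and the dual norm is a
maximum over these powers. So we may take $\bA=\mathbb C$ and $\norm\psi=1$. Let
$\Pi(x,x';\xi)$ be conjugation by $\tau(x,x';\xi)$. This is an isometric cocycle, and
it is parallel transport if $x'$ lies on the ray from $x$ to $\xi$. We have
$S^0_{a,c}=w(a,c;\cdot)^2\,\Pi(a,c;\cdot)$.

Fix $\xi_0\in\partial X$ and $Z\in\End E_o$ of norm one. Let $\eta$ be $Z$ times a
probability density on the cap of angular radius $K^{-2b/\sigma}$ about $\xi_0$, with
$C^1$ norm at most $K^C$. By (G2) and \eqref{eq:LY},
\[
  (\cM^0\psi)(\xi_0)Z=\int(\cM^0\psi)(\xi)\,\eta(\xi)\,d\nu_o(\xi)+O(K^{3\sigma-2}).
\]
In the summand of $\gamma$ we take $\gamma\xi$ as the new variable, which absorbs the
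factor $\mathsf J$. Then we insert the definition of $p_\gamma$ and split $\mathsf b$
and $\Pi$ at the point $o_\xi(t)$. Identifying $SX$ with $X\times\partial X$, we find
that the integral equals
\begin{equation}\label{eq:sphere}
  \int\chi(t-T)e^{2ikt}\int\psi(\xi)\,(L_t\Psi_2)(o,\xi)\,d\nu_o(\xi)\,dt,
\end{equation}
where
\[
  \Psi_2(x,\xi):=\sum_\gamma\zeta(\gamma^{-1}x)\,e^{2ik\,\mathsf b(x,\gamma o;\xi)}\,
  \Pi(x,\gamma o;\xi)\,\gamma\eta(\gamma^{-1}\xi).
\]
This is an equivariant section, hence a section over $SM$. The endpoint map
$SX\to\partial X$ is locally H\"older continuous, and $(\nabla\tau)\tau^{-1}$ is
bounded. Together with \eqref{eq:holder} this gives
$\norm{\Psi_2}_{C^\vartheta}\le K^{C_1}$ for some $\vartheta>0$ and $C_1$, and
\[
  \norm{\Pi(x,x';\xi)\Psi_2(x',\xi)-\Psi_2(x,\xi)}\le K^{C_1}d(x,x')
  \qquad(d(x,x')\le1).
\]

We now thicken the sphere $S_oX$, as in the equidistribution argument of Margulis. Let
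$\zeta'$ be a probability density on the ball of radius $K^{-C_1-2}$ about $o$, with
$C^1$ norm at most $K^C$. Let $\Psi_1$ be the periodization of
\[
  (x,\xi)\mapsto\zeta'(x)\,\mathsf J(o,x;\xi)\;\psi(\xi)\circ\Pi(o,x;\xi).
\]
The Liouville measure is $dx\,d\nu_x$, and $d(x_\xi(t),o_\xi(t))\le d(x,o)$. Therefore
the inner integral in \eqref{eq:sphere} equals
$\langle\Psi_1,L_t\Psi_2\rangle+O(K^{-2})$. After decreasing $\vartheta$ we have
$\norm{\Psi_1}_{C^\vartheta}\le K^{C_2}$. The numbers $\vartheta$, $C_1$ and $C_2$ do
not depend on $A$ or $\delta$. We choose $A$ by Lemma~\ref{la:mix} with $p=C_1+C_2+2$.
Then \eqref{eq:sphere} is $O(K^{\sigma-2})$, which proves \eqref{eq:cancel}.

From \eqref{eq:pert} and \eqref{eq:cancel} we get
$\norm{\cM\psi}_\infty\le CK^{-1/4}\norm\psi$. Applying \eqref{eq:LY} twice gives
\[
  \norm{\cM^2}\le CK^{4\sigma-\sigma A}+CK^{3\sigma-1/4}.
\]
Both exponents are negative, so $\norm{\cM^2}\le\frac12$ for large $K$.
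\end{proof}

\subsection{Scattering along a geodesic}\label{sec:line}

A wave travelling from $z$ to $x$ can leave the segment $[x,z]$ at any point. In the
following integral the factor $h(y)-h(z)$ suppresses the excursions which begin far
from $x$. This makes the bound uniform in $d(x,z)$. It is essential that the result has
the same H\"older exponent $\alpha$ as $f$ and $U$.

\begin{Proposition}\label{prop:line}
Let $U$ and $f$ be as above, let $x,x'\in X$ and
$h\colon X\to\operatorname{Hom}(E_x,E_{x'})$. Then
\[
  \cK(z):=\int_X\bigl(h(y)-h(z)\bigr)\,g(x,y)\,f(y,z)\,w(y,x;z)\,U(y,x;z)\,dy
\]
continues, and $\norm\cK_{x,\alpha}\le\abs k^C\norm h_{x,1/2}\norm f$ for $k\in D$.
\end{Proposition}

\begin{proof}
We omit the factor $\norm h_{x,1/2}\norm f$ from the bounds. Let
$\omega(t):=\max\{0,1-\abs t\}$ and $\omega_j(y):=\omega((y|z)_x-j)$ for
$0\le j\le\lceil d(x,z)\rceil$. These functions sum to one. Let $\cK_j(z)$ be the
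integral with $\omega_j$ inserted.

Fix $j$, and let $c\in[x,z]$ have distance $\min\{j,d(x,z)\}$ from $x$. By (G1),
$\omega_j$ is supported in a cone $\cC_c(x,z;L)$ with $L$ bounded. Below we work on a
somewhat larger cone of this kind. Put
\[
  \Xi_z(y):=\frac{w(x,y)\,w(y,z)}{w(x,z)\,w(c,y)^2},\qquad
  \Sigma_z(y):=\omega_j(y)\,\Xi_z(y)\bigl(h(y)-h(z)\bigr),
\]
and
\[
  \psi_z(y)Z:=\kappa\,\Sigma_z(y)\,\hat g(x,c;y)\,Z\,Q_{c,z}(y)\,U(c,x;z).
\]
Let $Y_{c,z}(y)$ be defined like $Y_c(y)$ in \eqref{eq:Y}, with $f(y,z)-f(y,c)$ in
place of $f(y,c)$. The cocycle identity gives
\begin{equation}\label{eq:Kj}
  \cK_j(z)=\int\psi_z(y)\,Y_c(y)\,dy+\int\psi_z(y)\,Y_{c,z}(y)\,dy .
\end{equation}

We estimate $\psi_z$. The function $\phi:=ikr-\frac12\log\theta$ is symmetric and
vanishes on the diagonal. Hence
\begin{align*}
  \log\Xi_z(y)={}&[\phi(x,y)-\phi(c,y)-\phi(x,z)+\phi(c,z)]\\
  &+[\phi(y,z)-\phi(c,z)-\phi(y,c)+\phi(c,c)].
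\end{align*}
Estimate \eqref{eq:cross1} applies to both brackets, to their increments in $y$, and to
the increments of $(y|z)_x$. As $\Im k$ is bounded, we get $\abs{\Xi_z}\le C$,
$\norm{\Xi_z}_{c,1/2}\le C\abs k$ and $\norm{\omega_j}_{c,1/2}\le C$ on the cone. By
\eqref{eq:base} we have there $(y|z)_x\ge j-C$ and $(y|y')_x\ge(y|y')_c+j-C$. Thus
\begin{equation}\label{eq:Sigma}
  \norm{\Sigma_z}_{c,1/2}\le C\abs k\,e^{-j/2}.
\end{equation}
Together with \eqref{eq:growth}, \eqref{eq:cross2} and \eqref{eq:source} this yields
$\norm{\psi_z}_{c,\sigma}\le\abs k^Ce^{-j/3}$.

Proposition~\ref{prop:back} applies to the first integral in \eqref{eq:Kj}. The second
one converges absolutely on $D$, because $(z|c)_y\ge d(c,y)-L$ on the support of
$\psi_z$. So $\cK_j(z)$ continues, and
\begin{equation}\label{eq:Kjbound}
  \norm{\cK_j(z)}\le\abs k^Ce^{-j/3}.
\end{equation}

Now let $z'\in X$ and $S:=(z|z')_x$. Let $j\le S-C_3$ with a large constant $C_3$. Then
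$c$ is $\delta_0$-close to the corresponding point of $[x,z']$, and $(z|z')_c\ge S-j$.
We may therefore use the same $c$ in \eqref{eq:Kj} for $z'$. By (G1), the products
$(y|x)_c$, $(y|z)_c$ and $(y|z')_c$ are bounded on both supports, and so is $(x|z')_c$.
We compare the factors for $z$ and $z'$.

By \eqref{eq:cross1} for the pairs $\{x,y\}$ and $\{z,z'\}$, the function $(y|z)_x$
changes by $O(e^{-(S-j)/2})$, and $\log\Xi_z$ by $\abs k$ times this. Also
$\norm{h(z)-h(z')}\le e^{-S/2}$. So
$\norm{\Sigma_z-\Sigma_{z'}}_\infty\le C\abs ke^{-S/2}$. Taking the geometric mean with
\eqref{eq:Sigma} gives
\[
  \norm{\Sigma_z-\Sigma_{z'}}_{c,1/4}\le C\abs k\,e^{-j/2}e^{-(S-j)/4}.
\]
Next, $Q_{c,z'}=Q_{c,z}Q_{z,z'}$ and $U(c,x;z')=Q_{z',z}(x)\,U(c,x;z)$. By
\eqref{eq:cross2}, both $\norm{Q_{z,z'}-1}_{c,\sigma}$ on the cone and
$\norm{Q_{z',z}(x)-1}$ are at most $Ce^{-\alpha(S-j)}$. Hence
\[
  \norm{\psi_z-\psi_{z'}}_{c,\sigma}\le\abs k^Ce^{-j/3}e^{-\alpha(S-j)}.
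\]
Finally, \eqref{eq:base} gives
$\norm{f(y,z)-f(y,z')}\le Ce^{-\alpha(S-j)-\alpha d(c,y)}$ on the supports. Inserting
these bounds in \eqref{eq:Kj} we obtain
\[
  \norm{\cK_j(z)-\cK_j(z')}\le\abs k^Ce^{-j/3}e^{-\alpha(S-j)}.
\]
For $j>S-C_3$ we use \eqref{eq:Kjbound} for $z$ and $z'$ separately. Since
$\alpha<1/3$, summation over $j$ gives $\norm{\cK(z)}\le\abs k^C$ and
$\norm{\cK(z)-\cK(z')}\le\abs k^Ce^{-\alpha S}$.
\end{proof}

\section{Summation of the Born series}\label{sec:born}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We fix $m$ much larger than the exponents $C$, which is possible since these do not
depend on $m$. Let $*$ denote composition of kernels.

Let first $k\in D_+$. Then $\norm g\le C\abs\kappa e^{-(\Lambda-1)r}$, while
$\Theta\le Ce^{(n-1)br}$. By the Schur test $G_0$ is a bounded operator on $L^2(X,E)$.
The kernel $R$ is bounded and has Schur norm at most $\frac12$. Since
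$(H-k^2)G_0=1+R$, the resolvent is $G_0(1+R)^{-1}$. Its kernel is therefore
\begin{equation}\label{eq:born}
  G_k=G_0+\sum_{j\ge1}u_j,\qquad u_j:=G_0*(-R)^{*j}.
\end{equation}
We introduce the formal power series
\[
  F:=\sum_{j\ge1}s^j(-R)^{*j},\qquad u:=g+G_0*F=g+\sum_{j\ge1}s^ju_j .
\]
As $g(x,z)$ is invertible, so is the series $u(x,z)$. We may thus define
\[
  f(x,z):=F(x,z)\,u(x,z)^{-1},\qquad U(x,x';z):=w(x',x;z)\,u(x,x';z).
\]
Both are equivariant, and $U$ satisfies the cocycle identity.

We derive two equations. We have $F=-sR-sR*F$ and $R=\rho\cdot(u-G_0*F)$. Multiplying
by $u(x,z)^{-1}$ from the right gives
\begin{equation}\label{eq:f}
  f(x,z)=-s\rho(x,z)-s\int W_1(y,z)\,f(y,z)\,w(y,x;z)\,U(y,x;z)\,dy,
\end{equation}
where
\begin{align*}
  W_1(y,z)&:=R(x,y)-\rho(x,z)G_0(x,y)\\
  &\phantom{:}=\bigl(\rho(x,y)-\rho(x,z)\bigr)g(x,y)-\rho(x,z)G^\flat(x,y).
\end{align*}
Next let $d(x,x')\le1$. In $u(x',z)-g(x',x;z)u(x,z)$ the terms of order zero in $s$
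cancel. Hence
\begin{equation}\label{eq:U}
  U(x',x;z)=\hat g(x',x;z)
  +w(x,x';z)\int W_2(y,z)\,f(y,z)\,w(y,x;z)\,U(y,x;z)\,dy,
\end{equation}
where
\begin{align*}
  W_2(y,z)&:=G_0(x',y)-g(x',x;z)G_0(x,y)\\
  &\phantom{:}=\bigl(g(x',x;y)-g(x',x;z)\bigr)g(x,y)
   +G^\flat(x',y)-g(x',x;z)G^\flat(x,y).
\end{align*}

The first terms of $W_1$ and $W_2$ have the form required in
Proposition~\ref{prop:line}, with $\norm h_{x,1/2}\le\abs k^{-m}$ and
$\norm h_{x,1/2}\le C\abs k$, respectively. The terms containing $G^\flat$ are
integrable and supported in $\{d(x,y)\le2\}$. They are estimated directly by
submultiplicativity of the norm. So whenever $U$ is admissible and $\norm f<\infty$,
the integral terms in \eqref{eq:f} and \eqref{eq:U} continue, and their norms
$\norm\cdot_{x,\alpha}$ are at most
\begin{equation}\label{eq:two}
  \abs k^{C-m}\norm f\qquad\text{and}\qquad\abs k^C\norm f ,
\end{equation}
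respectively.

We claim that for every $\ell\ge0$ the series $f$ and $U$, taken modulo $s^{\ell+1}$,
extend holomorphically to $D$ and satisfy there
\begin{equation}\label{eq:ind}
  \norm f\le2\abs k^{-m},\qquad
  \norm{U(x',x;\cdot)-\hat g(x',x;\cdot)}_{x,\alpha}\le2\abs k^{C-m}
  \quad(d(x,x')\le1),
\end{equation}
with $C$ from \eqref{eq:two}. It suffices to extend $U$ for $d(x,x')\le1$. Its other
values are products of these, and the cocycle identity persists by the identity
theorem. By Proposition~\ref{prop:par}(iii), the second bound in \eqref{eq:ind} makes
$U$ admissible.

For $\ell=0$ we have $f=0$ and $U=\hat g$. Assume the claim for $\ell$. Equation
\eqref{eq:f} expresses $f/s$ modulo $s^{\ell+1}$ through $f$ and $U$ modulo
$s^{\ell+1}$. By \eqref{eq:two} this truncation of $f/s$ continues, with norm at most
\[
  \abs k^{-m}+2\abs k^{C-2m}\le2\abs k^{-m}.
\]
This is the first bound in \eqref{eq:ind} for $\ell+1$. In \eqref{eq:U} we now write
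$f=s\cdot(f/s)$ and apply \eqref{eq:two} to $f/s$ and $U$ modulo $s^{\ell+1}$. This
gives the second bound for $\ell+1$, and the claim is proved.

It remains to recover $u$. Since $g(z,z)=\kappa$ and $w(z,z)=1$, we have
\[
  u(x,z)=w(x,z)\,U(x,z;z)\,u(z,z),\qquad u(z,z)=\kappa\,(1-\mathcal J(z))^{-1},
\]
where
\[
  \mathcal J(z):=\int G_0(z,y)\,f(y,z)\,w(y,z)\,U(y,z;z)\,dy .
\]
This is $\kappa\int Y_z(y)\,dy$ plus a term containing $G^\flat$. By
Proposition~\ref{prop:back} and \eqref{eq:ind} it continues, with norm at most
$\abs k^{C-m}$. Hence every $u_j$ extends holomorphically to $D$. Subdividing $[x,z]$
and using \eqref{eq:ind} we obtain for each $L$
\[
  \sum_{j=1}^\ell\norm{u_j(x,z)}\le C_L\abs k^{C-m}\qquad(d(x,z)\le L,\ k\in D),
\]
uniformly in $\ell$. So the series in \eqref{eq:born} converges on $D$ with locally
bounded partial sums, and its sum is holomorphic. This proves the first assertion. The
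second one follows by taking $m\ge C+p$, since $G_0=G^J$ for $r\le1$.
\end{proof}

\section{Applications and examples}\label{sec:app}

We first draw the conclusions for a general operator $H$. Then we turn to forms and to
Dirac operators.

\subsection{Spectrum and density of states}

The integrated density of states of $H$ is the von Neumann trace
\[
  N(\lambda):=\int_{\mathcal F}\tr\bigl(1_{(-\infty,\lambda]}(H)(x,x)\bigr)\,dx,
\]
where $\mathcal F$ is a fundamental domain of $\Gamma$. Let
$a_j:=\int_{\mathcal F}\tr\Phi_j(x,x)\,dx$, so that
$a_0=\operatorname{rk}E\cdot\operatorname{vol}M$. Let $\omega_n$ be the volume of the
Euclidean unit ball.

\begin{Theorem}\label{thm:spec}
There is $\lambda_0>0$ such that the following holds.
\begin{enumerate}[(i)]
\item The spectrum of $H$ contains $[\lambda_0,\infty)$ and is purely absolutely
  continuous in $(\lambda_0,\infty)$.
\item The spectrum of $H$ has only finitely many gaps.
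\item The function $N$ is real analytic on $(\lambda_0,\infty)$, and
  \[
    N'(\lambda)\sim\frac{\omega_n}{(2\pi)^n}\sum_{j\ge0}a_j
    \Bigl(\frac d{d\lambda}\Bigr)^{j+1}\lambda^{n/2}\qquad(\lambda\to\infty).
  \]
\end{enumerate}
\end{Theorem}

\begin{proof}
(i) Let $\lambda_0:=k_0^2$. By Theorem~\ref{thm:main} and Stone's formula, the spectral
measure of each $\varphi\in C_c^\infty(X,E)$ has a real analytic density on
$(\lambda_0,\infty)$. These vectors are dense, which proves absolute continuity. If the
spectrum missed an open subinterval of $(\lambda_0,\infty)$, all these densities would
vanish identically. Then $H$ would be bounded above, which is false.

(ii) We use two known results. For $\lambda\notin\spec H$ the projection
$1_{(-\infty,\lambda]}(H)$ belongs to the tensor product of $C^*_r(\Gamma)$ with the
compact operators \cite{BS}. For a torsion-free hyperbolic group $\Gamma$, every
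projection in this algebra has integer trace \cite{Pus}. So $N$ is an integer on each
gap. As the trace is faithful, different gaps give different integers. By (i) these are
at most $N(\lambda_0)<\infty$.

(iii) The kernel
$e_k(x,z):=(2\pi i)^{-1}\bigl(G_k(x,z)-G_{\bar k}(z,x)^*\bigr)$ is a distribution which
is holomorphic in $k$ for $\abs{\Im k}<\delta$. It is annihilated by $H-k^2$ in each
variable. By elliptic regularity it is holomorphic with values in smooth kernels.
Stone's formula gives
\[
  N'(k^2)=\int_{\mathcal F}\tr e_k(x,x)\,dx\qquad(k>k_0),
\]
and so $N$ is analytic. By the symmetry of the heat kernel,
$\Phi_j(x,z)-\Phi_j(z,x)^*$ vanishes to infinite order on the diagonal. Letting
$z\to x$ in Theorem~\ref{thm:main} we therefore get
\[
  e_k(x,x)=\frac1\pi\sum_{j=0}^J(\Im P_j)(0)\,\Phi_j(x,x)+O(k^{-p}).
\]
With $\lambda=k^2$ we have $P_j=\partial_\lambda^jP_0$, and $\pi^{-1}(\Im P_0)(0)$ is
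the Euclidean density of states $\omega_n(2\pi)^{-n}\partial_\lambda\lambda^{n/2}$.
\end{proof}

\subsection{Differential forms}

By the Weitzenb\"ock formula, Theorem~\ref{thm:spec} applies to the Hodge Laplacian
$\Delta_p$ on $X$ for all $0\le p\le n$. Since $d$ intertwines neighbouring degrees,
the absence of gaps for $\Delta_p$ could be due to only one of the two parts of the
Hodge decomposition. We show that it holds for both. For $p=1$ the coexact part is the
Maxwell operator.

\begin{Theorem}\label{thm:forms}
There is $\lambda_0$ with the following property. The restriction of $\Delta_p$ to the
closure of $d^*C_c^\infty(X,\Lambda^{p+1}T^*X)$, $0\le p\le n-1$, has spectrum containing
$[\lambda_0,\infty)$, and it is purely absolutely continuous in $(\lambda_0,\infty)$.
The same holds on the closure of $dC_c^\infty(X,\Lambda^{p-1}T^*X)$, $1\le p\le n$.
\end{Theorem}

\begin{proof}
Both subspaces reduce $\Delta_p$, so absolute continuity is inherited from
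Theorem~\ref{thm:spec}. Each has a dense subspace of smooth compactly supported forms,
whose spectral densities are real analytic above $\lambda_0$. Applying $d^*$ or $d$ to
rapidly oscillating forms shows that neither restriction is bounded above. As in the
proof of Theorem~\ref{thm:spec}(i), this excludes gaps above $\lambda_0$.
\end{proof}

\subsection{Dirac operators}

Let $\mathsf D$ be the lift to $X$ of a formally self-adjoint first order operator on
$M$ whose square is of Laplace type. Examples are $d+d^*$ and, if $M$ is spin, the
Dirac operator twisted by any Hermitian bundle with unitary connection.

\begin{Theorem}\label{thm:dirac}
There is $k_0$ such that the spectrum of $\mathsf D$ contains
$(-\infty,-k_0]\cup[k_0,\infty)$ and is purely absolutely continuous outside
$[-k_0,k_0]$.
\end{Theorem}

\begin{proof}
For $\varphi\in C_c^\infty(X,E)$, $\Re k>0$ and $\Im k>0$ we have
\[
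  \langle\varphi,(\pm\mathsf D-k)^{-1}\varphi\rangle
  =\langle\varphi,(\mathsf D^2-k^2)^{-1}(\pm\mathsf D+k)\varphi\rangle .
\]
By Theorem~\ref{thm:main} for $H=\mathsf D^2$, the spectral measures of $\varphi$ for
$\mathsf D$ and for $-\mathsf D$ have real analytic densities on $(k_0,\infty)$. The
principal symbol of $\mathsf D$ is invertible and odd, so neither operator is bounded
above. Again, a gap would force all these densities to vanish, which is impossible.
\end{proof}

\end{document}
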